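\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setenumerate{label=(\alph*), font=\normalfont}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\bbk}{\Bbbk}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vdim}{\operatorname{vdim}}

\begin{document}

\title[Subgroups of free $\mathbb{Q}$-groups]
{Representations of finitely generated subgroups of free $\mathbb{Q}$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


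\begin{abstract}
A free $\bbQ$-group is obtained from a free group by freely adjoining
unique roots of all orders.
We prove that its finitely generated subgroups are virtually limit groups,
so each has a subgroup of finite index with a faithful two-dimensional
representation.
The same holds for exponents in any ring with torsion-free additive group.
In particular, free $\bbQ[t]$-groups are locally linear, as
Jaikin-Zapirain anticipated.
More generally, the tensor completion of a torsion-free CSA group is locally
linear over $\bbC$ exactly when the group itself is.
We also show that the index needed to reach dimension two is unbounded.
Whether the whole free $\bbQ$-group is linear remains open.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $F$ be a non-abelian free group.
A \emph{$\bbQ$-group} is a group in which every element has exactly one
$m$th root for each $m \ge 1$.
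The \emph{free $\bbQ$-group} $F^{\bbQ}$ is the universal $\bbQ$-group
receiving a homomorphism from $F$.
More generally, let $A$ be a unital associative ring whose additive group
is torsion-free.
Any group $\Gamma$ has a \emph{tensor completion} $\Gamma^A$, in which
elements may be raised to exponents from $A$
(see \S\ref{sec:prelim}).

Free $\bbQ$-groups were constructed by Baumslag \cite{BaumslagRoots} and
the group $F^{\bbZ[t]}$ by Lyndon \cite{LyndonParam}.
The general theory is due to Myasnikov and Remeslennikov \cite{MR}.
Lyndon proved that $F^{\bbZ[t]}$ is fully residually free.
Its finitely generated subgroups are therefore \emph{limit groups}, that is,
finitely generated fully residually free groups, and they all embed in
$\SL_2(\bbC)$.
This was extended to completions of torsion-free hyperbolic groups in
\cite{BMR}, for rings such as $\bbZ[t]$ that are discriminated by $\bbZ$.

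These results break down once roots are adjoined.
The group $\langle a,b,c \mid a^2b^2=c^2 \rangle$ lies in $F^{\bbQ}$, yet
all of its images in free groups are cyclic \cite{LyndonEq}.
I.~Kapovich asked whether $F^{\bbQ}$ is nevertheless linear; see
\cite[Problem~F13]{BMS} and \cite[Problem~13.39(b)]{Kourovka}.
The closest result that we know is due to Jaikin-Zapirain
\cite[Theorem~6.1]{Jaikin}: every finitely generated subgroup of $F^{\bbQ}$
is linear over $\bbZ$.
That theorem does not bound the dimension.
In the same section he suggests that $F^{\bbQ[t]}$ may also be
\emph{locally linear}, meaning that its finitely generated subgroups are
linear, and leaves this open.

In this paper, we show that the effect of adjoining roots disappears in a
subgroup of finite index.

\begin{thm} \label{thm:free}
Every finitely generated subgroup of $F^A$ contains a limit group with
finite index.
Consequently, it is linear over $\bbZ$, and it has a subgroup of finite index
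that embeds in $\SL_2(\bbC)$.
\end{thm}

Taking $A=\bbQ[t]$ confirms Jaikin-Zapirain's suggestion.
Already for $A=\bbQ$, the theorem replaces local linearity by a dimension
bound that is uniform up to finite index.
To measure this for an arbitrary group $G$, let $\vdim(G)$ be the least $n$
such that every finitely generated subgroup of $G$ has a subgroup of finite
index that embeds in $\GL_n(\bbC)$.
We put $\vdim(G)=\infty$ if there is no such $n$.
Thus $\vdim(F^A)=2$.
We can also compute this invariant for completions of hyperbolic groups:

\begin{thm} \label{thm:hyperbolic}
Let $\Gamma$ be a torsion-free hyperbolic group.
Every finitely generated subgroup of $\Gamma^A$ has a subgroup of finite
index that is fully residually $\Gamma$.
Moreover,
\[
\vdim(\Gamma^A)=\vdim(\Gamma).
\]
\end{thm}

No cubulation of $\Gamma$ is assumed, so the theorem applies to torsion-free
cocompact lattices in $\operatorname{Sp}(d,1)$.
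By comparison, Tholozan and Tsouvalas \cite{TT} found amalgams of such
lattices along maximal cyclic subgroups that are not linear.

The structure theory of tensor completions is developed in \cite{MR} for
\emph{CSA groups}, the groups whose maximal abelian subgroups are malnormal.
In this generality we lose control of the dimension, but we can still decide
local linearity:

\begin{thm} \label{thm:CSA}
Let $\Gamma$ be a torsion-free CSA group.
Then $\Gamma^A$ is locally linear over $\bbC$ if and only if $\Gamma$ is
locally linear over $\bbC$.
\end{thm}

We do not settle Kapovich's question.
A uniform bound on the index in Theorem~\ref{thm:free} would answer it
positively, by induction of representations and Mal'cev's local theorem
\cite{Malcev}.
However, there is no such bound:

\begin{thm} \label{thm:index}
For every positive integer $d$, there is a $4$-generated subgroup of
$F^{\bbQ}$ in which no subgroup of index at most $d$ embeds in $\GL_2(\bbk)$,
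for any field $\bbk$.
\end{thm}

The proofs are elementary.
Passing to a finite cover in order to obtain a limit group is modelled on
the orientation cover of the surface with fundamental group
$\langle a,b,c \mid a^2b^2=c^2 \rangle$.
Further virtual limit groups were found by Wise \cite{WiseVirtual}.
We combine this idea with Baumslag's method of big powers
\cite{BaumslagGFP,BMR}, in a form that survives passage to finite index and
can therefore be iterated.

We collect the background on tensor completions in \S\ref{sec:prelim} and
reduce to a single amalgam.
In \S\ref{sec:roots}, we trade roots for commuting stable letters.
Theorems~\ref{thm:free} and~\ref{thm:hyperbolic} are proved in
\S\ref{sec:hyperbolic}, and Theorem~\ref{thm:CSA} in \S\ref{sec:linear}.
In \S\ref{sec:two}, we exhibit an identity satisfied by square roots of
$2\times 2$ matrices and deduce Theorem~\ref{thm:index}.

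\section{Preliminaries}
\label{sec:prelim}

The ring $A$ is always unital and associative, with torsion-free additive
group.
An \emph{$A$-group} is a group $G$ with a map $G \times A \to G$, written
$(g,\alpha)\mapsto g^\alpha$, such that
\[
g^1=g,\qquad g^{\alpha+\beta}=g^\alpha g^\beta,\qquad
(g^\alpha)^\beta=g^{\alpha\beta},\qquad
(hgh^{-1})^\alpha=hg^\alpha h^{-1},
\]
and such that $(gh)^\alpha=g^\alpha h^\alpha$ whenever $g$ and $h$ commute.
The tensor completion $\Gamma \to \Gamma^A$ is the universal homomorphism
from $\Gamma$ to an $A$-group.

A subgroup $C$ of $G$ is \emph{malnormal} if $C \cap gCg^{-1}=1$ for all
$g \in G \setminus C$.
In a CSA group, the centralizer of a non-trivial element is the unique maximal
abelian subgroup containing it.
Subgroups of CSA groups are CSA, and so are free groups and torsion-free
hyperbolic groups.
We will use two further consequences of the definition.

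First, roots are unique in a torsion-free CSA group.
Indeed, if $x^m=y^m \ne 1$, then $x$ and $y$ lie in the same abelian
centralizer, so $(xy^{-1})^m=1$.
Second, a solvable subgroup $S$ of a CSA group is abelian.
If $S \ne 1$, then it has a non-trivial abelian normal subgroup $N$, and by
malnormality $S$ lies in the maximal abelian subgroup containing $N$.

The following description of tensor completions is the main result of
\cite{MR}.

\begin{thm}[Myasnikov, Remeslennikov] \label{thm:MR}
Let $\Gamma$ be a torsion-free CSA group.
\begin{enumerate}
\item If $C$ is a maximal abelian subgroup of $\Gamma$ and $B$ is a
torsion-free abelian group containing $C$, then $\Gamma *_C B$ is a
torsion-free CSA group.
\item The group $\Gamma^A$ is a torsion-free CSA group containing $\Gamma$.
It is the union of a well-ordered chain of subgroups $\Gamma_\nu$, where
$\Gamma_0=\Gamma$, unions are taken at limit ordinals, and each
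$\Gamma_{\nu+1}$ is obtained from $\Gamma_\nu$ as in \textup{(a)}.
\end{enumerate}
\end{thm}

In \cite{MR}, a family of pairwise non-conjugate maximal abelian subgroups is
extended at each stage.
The chain in (b) is obtained by extending the members of the family one at
a time.

\begin{lem} \label{lem:reduction}
Let $\mathcal{C}$ be a class of finitely generated groups, closed under
isomorphisms and finitely generated subgroups.
Suppose that $G *_C B \in \mathcal{C}$ whenever $G \in \mathcal{C}$ is a
non-trivial torsion-free CSA group, $C$ is a maximal abelian subgroup of $G$,
and $B \supseteq C$ is a torsion-free abelian group with $B/C$ finitely
generated.

If $\Gamma$ is a torsion-free CSA group whose finitely generated subgroups
lie in $\mathcal{C}$, then the finitely generated subgroups of $\Gamma^A$ lie
in $\mathcal{C}$.
\end{lem}

\begin{proof}
We may assume $\Gamma \ne 1$.
We prove the statement for each $\Gamma_\nu$ by transfinite induction.
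Limit ordinals are immediate, so let $K$ be a finitely generated subgroup of
$\Gamma_{\nu+1}=\Gamma_\nu *_{C_\nu} B_\nu$.
Choose finitely generated subgroups $G \subseteq \Gamma_\nu$ and
$D \subseteq B_\nu$ with $K \subseteq \langle G,D\rangle$.
Since $D \cap C_\nu$ is finitely generated, we may enlarge $G$ so that it
contains $D \cap C_\nu$ and some non-trivial element $u \in C_\nu$.

Put $C=G \cap C_\nu$ and $B=DC$.
Then $C$ is the centralizer of $u$ in $G$, so it is maximal abelian in $G$.
Also $B/C$ is finitely generated, and
\[
B \cap C_\nu=(D \cap C_\nu)C=C.
\]
By the normal form theorem for amalgams, $\langle G,B \rangle \cong G *_C B$.
The inductive hypothesis gives $G \in \mathcal{C}$.
Hence $G *_C B$ and its subgroup $K$ lie in $\mathcal{C}$.
\end{proof}

A group $H$ is \emph{fully residually $\Gamma$} if, for each finite subset of
$H \setminus \{1\}$, some homomorphism $H \to \Gamma$ kills none of its
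elements.
This property passes to subgroups.
The next lemma is a standard form of an argument of Mal'cev \cite{Malcev}.

\begin{lem} \label{lem:ultra}
Let $H$ be a finitely generated group that is fully residually $\Gamma$.
If $\Gamma$ embeds in $\GL_n(\bbC)$, then so does $H$.
The same holds for $\SL_n(\bbC)$.
\end{lem}

\begin{proof}
Choose homomorphisms $\varphi_i \colon H \to \Gamma$, for $i \ge 1$, such that
each non-trivial element is killed by only finitely many of them.
They define an embedding of $H$ in $\GL_n(L)$, respectively $\SL_n(L)$, where
$L$ is a non-principal ultrapower of $\bbC$.
The matrix entries of the image lie in a finitely generated field of
characteristic $0$, which embeds in $\bbC$.
\end{proof}

\section{Adjoining Roots}
\label{sec:roots}

In this section, $G$ is an arbitrary group and $C$ is an abelian subgroup.
For $r \ge 0$, write
\[
E_r(G,C) := G *_C (C \times \bbZ^r).
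\]
We show that any abelian extension of $C$ by finitely many generators can be
replaced, up to finite index, by one of this form.

\begin{lem} \label{lem:kernel}
Let $C \subseteq B' \subseteq B$ be abelian groups, and let $T$ be a
transversal for $B'$ in $B$.
Let $K$ be the kernel of the homomorphism $G *_C B \to B/B'$ that kills $G$
and restricts to the quotient map on $B$.
Then $K$ is the free product of $B'$ and the groups $tGt^{-1}$, for $t \in T$,
amalgamated over their common subgroup $C$.
\end{lem}

\begin{proof}
Put $P=G *_C B$.
Its Bass--Serre tree has vertex set $P/G \sqcup P/B$ and edge set $P/C$.
Since $KB=P$, the group $K$ is transitive on $P/B$.
Since $K$ is normal and contains $G$, its orbits on $P/G$ and on $P/C$ are
both indexed by $P/K \cong B/B'$.
Thus the star with centre $B$, edges $tC$ and endpoints $tG$, for $t \in T$,
maps isomorphically onto the quotient graph.

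The stabilizers in $K$ of these cells are $B'$, $tCt^{-1}$ and $tGt^{-1}$,
respectively.
As $B$ is abelian, each $t$ centralizes $C$.
The claim now follows from the structure theorem for groups acting on trees
with a tree as fundamental domain \cite[\S I.4]{Serre}.
\end{proof}

\begin{prop} \label{prop:roots}
Let $B \supseteq C$ be an abelian group such that $B/C$ is finitely generated,
and let $d$ be the order of the torsion subgroup of $B/C$.
Then $G *_C B$ has a normal subgroup of index $d$ that embeds in $E_r(G,C)$
for some $r$.
\end{prop}

\begin{proof}
Lift a free complement of the torsion subgroup of $B/C$ to $B$.
This gives a subgroup $B'=C \times \bbZ^s$ of index $d$ in $B$.
By Lemma~\ref{lem:kernel}, the kernel $K$ of $G *_C B \to B/B'$ is the free
product of $B'$ and $d$ copies of $G$, amalgamated over $C$.

Now apply the lemma to $B' \subseteq B' \times \bbZ$.
The kernel of
\[
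E_{s+1}(G,C)=G *_C (B' \times \bbZ) \longrightarrow \bbZ
\]
is the free product of $B'$ and infinitely many copies of $G$, amalgamated
over $C$.
In both amalgams, $C$ maps to each factor by the given inclusion.
By the normal form theorem, $B'$ and any $d$ of the copies of $G$ generate a
subgroup isomorphic to $K$.
\end{proof}

For later use, note that each element of $E_r(G,C)$ outside $G$ can be
written as
\begin{equation} \label{eq:word}
g_0z_1g_1 \cdots z_kg_k,
\end{equation}
where $k \ge 1$, the $z_i$ are non-trivial elements of $\bbZ^r$, all $g_i$
lie in $G$, and $g_1,\ldots,g_{k-1} \notin C$.
It suffices to take an alternating expression with $k$ minimal.

\section{Free and Hyperbolic Groups}
\label{sec:hyperbolic}

Throughout this section, $\Gamma$ is a torsion-free hyperbolic group.
Besides the CSA condition, we need only its \emph{big powers property}.
This goes back to Baumslag \cite{BaumslagGFP} for free groups and to
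Ol'shanskii \cite{Olshanskii} in general; see also \cite{BMR}.

\begin{thm}[Baumslag, Ol'shanskii] \label{thm:BP}
Let $v_1,\ldots,v_k$ be non-trivial elements of $\Gamma$, where $k \ge 1$,
such that $[v_i,v_{i+1}] \ne 1$ for $1 \le i<k$.
There is an integer $M$ such that $v_1^{n_1}\cdots v_k^{n_k} \ne 1$ whenever
$|n_i| \ge M$ for all $i$.
\end{thm}

We require a version in which the coefficients lie in a finite extension.

\begin{lem} \label{lem:powers}
Let $G$ be a CSA group, and let $N$ be a normal subgroup that is fully
residually $\Gamma$.
Let $u \in N$ be non-trivial, with centralizer $C$ in $G$.
Suppose that $k \ge 1$, that $g_0,\ldots,g_k \in G$, and that
$g_1,\ldots,g_{k-1} \notin C$.
Then
\[
g_0u^{n_1}g_1\cdots u^{n_k}g_k \ne 1
\]
whenever all $|n_i|$ are sufficiently large.
\end{lem}

\begin{proof}
Put $p_i=g_0\cdots g_{i-1}$ and $u_i=p_iup_i^{-1} \in N$.
The displayed element is trivial exactly when
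\begin{equation} \label{eq:conjugates}
u_1^{n_1}\cdots u_k^{n_k}=(g_0\cdots g_k)^{-1}.
\end{equation}
For $1 \le i<k$, malnormality gives $g_iug_i^{-1} \notin C$, so
$[u_i,u_{i+1}] \ne 1$.
Choose $\varphi \colon N \to \Gamma$ killing none of the $u_i$ and none of
these commutators.
Let $M$ be given by Theorem~\ref{thm:BP} for the image under $\varphi$ of the
sequence
\[
u_1,\ldots,u_{k-1},u_k,u_{k-1},\ldots,u_1.
\]

Suppose that \eqref{eq:conjugates} has solutions with $\min_i |n_i|$
arbitrarily large.
Choose one solution $(n_i)$ with all $|n_i| \ge M$, and then another $(n_i')$
with all $|n_i'| \ge M+|n_k|$.
Comparing them gives
\[
u_1^{n_1}\cdots u_{k-1}^{n_{k-1}}\,u_k^{n_k-n_k'}\,
u_{k-1}^{-n_{k-1}'}\cdots u_1^{-n_1'}=1.
\]
Applying $\varphi$ contradicts the choice of $M$.
\end{proof}

\begin{prop} \label{prop:centralizer}
Let $G$ be a non-trivial torsion-free CSA group, and let $C$ be a maximal
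abelian subgroup.
If $G$ has a subgroup $H$ of finite index $m$ that is fully residually
$\Gamma$, then $E_r(G,C)$ also has a subgroup of index $m$ that is fully
residually $\Gamma$.
\end{prop}

\begin{proof}
Let $N$ be the normal core of $H$.
Since $C$ is infinite, we may choose $1 \ne u \in C \cap N$.
Each homomorphism $\ell \colon \bbZ^r \to \bbZ$ defines a retraction
\[
\pi_\ell \colon E_r(G,C) \to G, \qquad
\pi_\ell(z)=u^{\ell(z)} \quad (z \in \bbZ^r).
\]
The subgroup $\widetilde{H}=\pi_0^{-1}(H)$ has index $m$.
Because $u \in N$, all the $\pi_\ell$ induce the same homomorphism to $G/N$.
Therefore $\pi_\ell(\widetilde{H}) \subseteq H$ for every $\ell$.

Let $S$ be a finite subset of $\widetilde{H} \setminus \{1\}$.
Write each element of $S \setminus G$ in the form \eqref{eq:word}, and choose
$\ell$ to be non-zero on the finitely many $z_i$ that occur.
By Lemma~\ref{lem:powers}, the retraction $\pi_{n\ell}$ kills none of these
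elements when $n$ is large.
It also fixes $S \cap G$.
Composing with a suitable homomorphism $H \to \Gamma$, we obtain a
homomorphism $\widetilde{H} \to \Gamma$ that kills no element of $S$.
\end{proof}

\begin{cor} \label{cor:step}
In the situation of Proposition~\ref{prop:centralizer}, let $B \supseteq C$ be
an abelian group such that $B/C$ is finitely generated, with torsion subgroup
of order $d$.
Then $G *_C B$ has a subgroup of index at most $dm$ that is fully residually
$\Gamma$.
\end{cor}

\begin{proof}
Embed the subgroup from Proposition~\ref{prop:roots} in $E_r(G,C)$ and
intersect it with the subgroup from Proposition~\ref{prop:centralizer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
Let $\mathcal{C}_\Gamma$ be the class of finitely generated groups having a
subgroup of finite index that is fully residually $\Gamma$.
By Corollary~\ref{cor:step}, it satisfies the hypotheses of
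Lemma~\ref{lem:reduction}.
This proves the first assertion.

Since $\Gamma \subseteq \Gamma^A$, we have $\vdim(\Gamma) \le \vdim(\Gamma^A)$.
For the converse, suppose that a subgroup $\Gamma'$ of finite index $j$ in
$\Gamma$ embeds in $\GL_n(\bbC)$.
Given a finitely generated subgroup of $\Gamma^A$, pass to a subgroup $H$ of
finite index that is fully residually $\Gamma$.
Let $H'$ be the intersection of the subgroups of index at most $j$ in $H$.
There are finitely many of these, since $H$ is finitely generated, so $H'$ has
finite index.
Every homomorphism $H \to \Gamma$ maps $H'$ into $\Gamma'$.
Thus $H'$ is fully residually $\Gamma'$, and it embeds in $\GL_n(\bbC)$ by
Lemma~\ref{lem:ultra}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Let $F_2$ be free of rank $2$.
The finitely generated subgroups of $F$ embed in $F_2$, so
Lemma~\ref{lem:reduction} applies to $F$ and the class $\mathcal{C}_{F_2}$.
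Hence a finitely generated subgroup $K$ of $F^A$ contains a limit group $H$
with finite index.
Since $F_2$ embeds in $\SL_2(\bbC)$, so does $H$ by Lemma~\ref{lem:ultra}.

By a theorem of Wise \cite{WiseBook}, limit groups are virtually special, and
hence linear over $\bbZ$.
Inducing a faithful integral representation from $H$ to $K$ completes the
proof.
\end{proof}

\begin{rem}
The index is explicit.
Suppose that $G_0$ is a non-trivial finitely generated free group and
\[
G_i=\langle G_{i-1},t_i \mid t_i^{m_i}=w_i \rangle \qquad (1 \le i \le h),
\]
where $m_i \ge 1$ and $\langle w_i \rangle$ is maximal abelian in $G_{i-1}$.
By Theorem~\ref{thm:MR}(a) and Corollary~\ref{cor:step}, the group $G_h$
contains a limit group of index at most $m_1\cdots m_h$, whatever the words
$w_i$ may be.
\end{rem}

\section{Linear CSA Groups}
\label{sec:linear}

We now prove Theorem~\ref{thm:CSA}.
Here we do not assume the big powers property, and instead send the stable
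letters to transvections in a larger representation.
Proving faithfulness by a leading coefficient in an auxiliary parameter is a
classical method for amalgams; see \cite{Shalen}, and \cite{DT} for recent work
on their linearity.
The CSA condition supplies the matrix coefficient that we need.

\begin{lem} \label{lem:function}
Let $G \subseteq \GL_n(\bbC)$ be a countable CSA group, and let $C$ be the
centralizer in $G$ of an element $u \ne 1$.
There is a regular function $f$ on $\GL_n(\bbC)$, invariant under left and
right multiplication by $C$, whose set of zeros in $G$ is exactly $C$.
\end{lem}

\begin{proof}
For $x \in \GL_n(\bbC)$, write $u_x=xux^{-1}$.
Given a monomial $w$ in two non-commuting variables, of degree at most $n^2$,
define
\[
f_w(x)=\tr\big((uu_x-u_xu)\,w(u,u_x)\big).
\]
Right multiplication of $x$ by an element of $C$ does not change the pair
$(u,u_x)$, while left multiplication conjugates the pair simultaneously.
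Thus $f_w$ has the required invariance, and it vanishes on $C$.

Suppose that all $f_w$ vanish at $g \in G$.
Let $R$ be the unital algebra generated by $u$ and $u_g$.
It is spanned by the monomials of degree at most $n^2$, so $uu_g-u_gu$ lies in
the ideal
\[
J=\{y \in R \mid \tr(yR)=0\}.
\]
All positive powers of an element of $J$ have trace zero.
Hence $J$ consists of nilpotent matrices and is a nilpotent ideal.
Since $R/J$ is commutative, the group
$\langle u,u_g \rangle \subseteq R^\times$ is solvable.
It is therefore abelian, as $G$ is CSA.
Thus $u_g \in C \cap gCg^{-1}$, which forces $g \in C$.

Consequently, vanishing at any given $g \in G \setminus C$ is a proper linear
condition on linear combinations of the $f_w$.
A complex vector space of finite dimension is not a countable union of proper
subspaces, so some linear combination $f$ has the desired property.
\end{proof}

\begin{prop} \label{prop:linear}
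Let $G$ be a non-trivial finitely generated torsion-free CSA group, and let $C$
be a maximal abelian subgroup.
If $G$ is linear over $\bbC$, then so is $E_r(G,C)$.
\end{prop}

\begin{proof}
If $G=C$, then $E_r(G,C)$ is free abelian of finite rank.
Assume therefore that $G \ne C$.
Embed $G$ in some $\GL_n(\bbC)$ and take $f$ from Lemma~\ref{lem:function}.
Let $G$ act on regular functions by $(g\phi)(x)=\phi(xg)$, and let $W$ be the
span of the orbit of $f$.
The space $W$ is finite-dimensional, and its elements are invariant under left
multiplication by $C$.

Define an endomorphism $e$ of $W$ by $e(\phi)=\phi(1)f$.
For $c \in C$ and $g \in G$, we have
\[
ce=ec=e, \qquad ege=f(g)e.
\]
In particular, $e^2=0$.
Moreover $e \ne 0$, since $e(gf)=f(g)f \ne 0$ for $g \notin C$.
Fix an injective homomorphism $\lambda \colon \bbZ^r \to \bbC$.
For each $s \in \bbC$, the action of $G$ on $W$ extends to a representation
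$\rho_s$ of $E_r(G,C)$ by
\[
\rho_s(z)=1+s\lambda(z)e \qquad (z \in \bbZ^r).
\]

The image under $\rho_s$ of an element \eqref{eq:word} is a polynomial in $s$.
Its coefficient of $s^k$ is
\[
\Big(\prod_{i=1}^{k}\lambda(z_i)\Big)
\Big(\prod_{i=1}^{k-1}f(g_i)\Big)\,g_0\,e\,g_k \ne 0.
\]
Since $k \ge 1$, this element lies in $\ker \rho_s$ for only finitely many $s$.
As $E_r(G,C)$ is countable, we may choose $s$ with $\ker \rho_s \subseteq G$.
The direct sum of $\rho_s$ and the retraction
$E_r(G,C) \to G \subseteq \GL_n(\bbC)$ that kills $\bbZ^r$ is then faithful.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CSA}]
One direction follows from the inclusion $\Gamma \subseteq \Gamma^A$.
For the other, let $\mathcal{C}$ be the class of finitely generated groups that
are linear over $\bbC$, and let $G *_C B$ be an amalgam as in
Lemma~\ref{lem:reduction}.
By Propositions~\ref{prop:roots} and~\ref{prop:linear}, it has a linear
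subgroup of finite index.
The induced representation shows that $G *_C B \in \mathcal{C}$.
Now apply Lemma~\ref{lem:reduction}.
\end{proof}

\section{Two-Dimensional Representations}
\label{sec:two}

It remains to prove Theorem~\ref{thm:index}.
Let $a$ and $g$ be distinct elements of a basis of $F$.
For $k=1,2$, define elements of $F^{\bbQ}$ by
\[
w_k=a^{-k}ga^kg^{-1}, \qquad s_k=w_k^{1/2}, \qquad c_k=a^ks_k.
\]

\begin{lem} \label{lem:noncommuting}
The elements $c_1$ and $c_2$ do not commute.
\end{lem}

\begin{proof}
The words $w_1$ and $w_2$ are cyclically reduced of lengths $4$ and $6$, and
neither is a proper power.
In particular, $w_2$ is not conjugate in $F$ to a power of $w_1$.
It therefore fixes a unique vertex in the Bass--Serre tree of
\[
P_1=\langle F,t_1 \mid t_1^2=w_1 \rangle,
\]
so its centralizer in $P_1$ lies in $F$ and equals $\langle w_2 \rangle$.
Two applications of Theorem~\ref{thm:MR}(a) show that
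\[
P=\langle P_1,t_2 \mid t_2^2=w_2 \rangle
\]
is a torsion-free CSA group.
Thus $P$ embeds in $P^{\bbQ}$.

By uniqueness of roots, the natural homomorphism $F^{\bbQ} \to P^{\bbQ}$ sends
$c_k$ to $a^kt_k \in P$.
Killing $F$ gives a homomorphism $P \to \bbZ/2\bbZ * \bbZ/2\bbZ$, which takes
$at_1$ and $a^2t_2$ to the two standard generators.
These do not commute.
\end{proof}

\begin{prop} \label{prop:GL2}
The group $Q=\langle a,g,s_1,s_2 \rangle$ does not embed in $\GL_2(\bbk)$ for
any field $\bbk$.
\end{prop}

\begin{proof}
Suppose that it does.
We may take $\bbk$ to be algebraically closed.
A non-abelian CSA group has trivial centre, so $Q$ embeds in $\PGL_2(\bbk)$.
Lift $a$, $g$ and $s_k$ to matrices $\alpha$, $\gamma$ and $\sigma_k$ in
$\SL_2(\bbk)$, and put $\beta=\gamma\alpha\gamma^{-1}$.
Then $\sigma_k^2=\varepsilon_k\alpha^{-k}\beta^k$ with $\varepsilon_k=\pm 1$.
The Cayley--Hamilton identity $\tr(\sigma_k)\sigma_k=1+\sigma_k^2$ gives
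\begin{equation} \label{eq:CH}
\tr(\sigma_k)\,\alpha^k\sigma_k=\alpha^k+\varepsilon_k\beta^k.
\end{equation}

A matrix of trace zero in $\SL_2(\bbk)$ has scalar square.
Since $Q$ is torsion-free and $s_k$ and $c_k$ are non-trivial, both $\sigma_k$
and $\alpha^k\sigma_k$ have non-zero trace.
The right side of \eqref{eq:CH} has trace $(1+\varepsilon_k)\tr(\alpha^k)$.
This is already a contradiction in characteristic $2$, and otherwise it forces
$\varepsilon_k=1$.

Thus $c_k$ is represented by $\alpha^k+\beta^k$.
Because $\alpha$ and $\beta$ have the same trace,
\[
\alpha^2+\beta^2=\tr(\alpha)(\alpha+\beta)-2.
\]
Hence $c_1$ and $c_2$ commute, contrary to Lemma~\ref{lem:noncommuting}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Let $Q_d \subseteq F^{\bbQ}$ be generated by the roots of order $d!$ of $a$,
$g$, $s_1$ and $s_2$.
A subgroup of index at most $d$ in $Q_d$ contains $x^{d!}$ for every
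$x \in Q_d$, and therefore contains $Q$.
The theorem follows from Proposition~\ref{prop:GL2}.
\end{proof}

\begin{rem}
The same argument shows that, for any fixed $n$, the finitely generated
subgroups of $F^{\bbQ}$ embed in $\GL_n(\bbC)$ up to \emph{bounded} index only
if they all embed in $\GL_n(\bbC)$.
We do not know whether this happens for some $n \ge 3$.
\end{rem}

\end{document}
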